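\documentclass[11pt]{amsart}
\usepackage{amssymb,amsfonts}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{theorem}[thm]{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{conjecture}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\sM}{{\mathcal M}}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\sG}{{\mathcal G}}
\newcommand{\sF}{{\mathcal F}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sQ}{{\mathcal Q}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bE}{{\mathbb E}}
\newcommand{\bL}{{\mathbb L}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bZ}{{\mathbb Z}}
\DeclareMathOperator{\Gr}{Gr}

\begin{document}

\title{A Lefschetz theorem for the Faber class}
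\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Faber's conjecture compares $\sM_g$ with a smooth projective variety
of dimension $g-2$ and fundamental class $\lambda_g\lambda_{g-1}$.
We represent this class by a canonical holomorphic foliation with
leaves of dimension $g-2$, and prove the Lefschetz hyperplane theorem
for the foliation, in the full range and with arbitrary local
coefficients. We also prove that Faber's pairing is perfect on the
transcendental cohomology of degree at most $g-2$ of every
generically finite cover of $\Mbar_g$. The corresponding statement
for tautological classes is not proved here.
\end{abstract}
\maketitle

\section{Introduction}
The moduli space $\sM_g$ of smooth complex curves has dimension
$3g-3$ and is not compact. Its intersection theory nevertheless
resembles that of a compact space of dimension $g-2$. The purpose of
this paper is to exhibit a geometric object of that dimension and to
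prove Lefschetz theorems for it. Throughout, $g\geq3$.

Let $\bE$ be the Hodge bundle on the moduli space $\Mbar_g$ of stable
curves and let $\lambda_i=c_i(\bE)$. We call $\lambda_g\lambda_{g-1}$
the \emph{Faber class}. It has codimension $2g-1$ and vanishes on the
boundary, so integration against it is a linear form on algebraic
classes of codimension $g-2$ on $\sM_g$. On the tautological ring
$R^*(\sM_g)$, which vanishes above that codimension by Looijenga's
theorem \cite{Lo}, this linear form is determined by Faber's formula
$$
\int_{\Mbar_{g,n}}\lambda_g\lambda_{g-1}\prod_{j=1}^n\psi_j^{d_j}
=\frac{(2g-3+n)!\,|B_{2g}|}{2^{2g-1}(2g)!\prod_{j=1}^n(2d_j-1)!!},
$$
where $d_j\geq1$ and $\sum d_j=g-2+n$. The formula follows from work
of Getzler--Pandharipande \cite{GP} and Givental \cite{Gi}, and Liu
and Xu \cite{LX} gave a direct proof.

\subsection*{Faber's conjecture}
The formula is one part of Faber's prediction \cite{Fa} that
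$R^*(\sM_g)$ behaves like the algebraic cohomology of a smooth
projective variety of dimension $g-2$. Pixton \cite{Pi} has shown
that Poincar\'e duality fails for $g=25$. His class in the kernel of
the pairing has codimension $12$, which is above the middle, and the
computations reported in \cite{Pi} suggest no failure in the lower
half of the degrees.

This is what one would see if the Faber class were a multiple of the
class of a complete intersection $Z\subset\sM_g$ of dimension $g-2$.
Restriction to $Z$ would be bijective on $H^k$ for $k<g-2$ and
injective for $k=g-2$. The hard Lefschetz theorem on $Z$ would then
leave the pairing without kernel in these degrees, and would say
nothing about higher ones. However, for $g\geq4$ no complete
subvariety of $\sM_g$ is known to reach the bound $g-2$ of Diaz
\cite{Di}.

We replace $Z$ by a foliation. Let $\sG$ be the space of pairs
$(C,\Pi)$, where $C$ is a smooth curve and $\Pi\subset H^0(C,K)$ is a
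two-dimensional subspace. Move $(C,\Pi)$ so that
$\Pi\subset H^1(C,\bC)$ stays constant. On a dense open subset
$\sG^\circ\subset\sG$ this defines a holomorphic foliation $\sF$ with
leaves of dimension $g-2$. We call it the \emph{Faber foliation},
because the Faber class is represented by the average of the volume
forms normal to its leaves (Proposition \ref{crofton}). Let $\sO_\sF$
be the sheaf of holomorphic functions on $\sG^\circ$ that are locally
constant along the leaves. Its cohomology is the holomorphic de Rham
cohomology along $\sF$.

\begin{theorem}\label{main1}
Let $M\to\sM_g$ be any covering space, finite or infinite, let
$\sG_M^\circ$ be the pull-back of $\sG^\circ$, and let $\bL$ be a
complex local system of finite rank on $M$. The restriction map
$$H^k(M,\bL)\longrightarrow H^k(\sG^\circ_M,\sO_\sF\otimes\bL)$$
is bijective for $k<g-2$ and injective for $k=g-2$.
\end{theorem}

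The second theorem concerns the pairing itself. For a smooth
projective variety $Y$, the \emph{transcendental cohomology} $T^k(Y)$
is the smallest rational Hodge substructure of $H^k(Y,\bQ)$ whose
complexification contains $H^{k,0}(Y)$.

\begin{theorem}\label{main2}
Let $Y$ be a smooth connected projective variety with a generically
finite surjective morphism to $\Mbar_g$, and let $L$ be an ample
class on $Y$. For $0\leq k\leq g-2$, the pairing
$$
\langle\alpha,\beta\rangle
=\int_Y\lambda_g\lambda_{g-1}\,L^{g-2-k}\,\alpha\,\beta
$$
is perfect on $T^k(Y)$, and
$i^{k^2}\langle\alpha,\bar\alpha\rangle>0$ for every nonzero
holomorphic $k$-form $\alpha$. For $k>g-2$, the Faber class
annihilates $T^k(Y)$.
\end{theorem}

More generally, Theorem \ref{kernel} determines the holomorphic forms
killed by the Faber class on any variety whose image in $\Mbar_g$
contains a sufficiently general curve. The answer is the same as for
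a general complete intersection of dimension $g-2$.

The range in Theorem \ref{main1} depends on a dimension count that
must hold over the whole of $\sM_g$, special curves included. We
prove that the pairs consisting of a curve and a quadric of rank at
most four through its canonical image form a space of pure dimension
$4g-7$ (Theorem \ref{quadrics}).

These results fall short of the lower half of Faber's conjecture for
$R^*(\sM_g)$. Theorem \ref{main1} applies to tautological classes,
but it does not concern the pairing. Theorem \ref{main2} concerns the
pairing, but tautological classes of positive degree are not
transcendental. The missing statement is Conjecture \ref{conj}.

The analogous foliation for a single one-form is the isoperiodic
foliation, studied by McMullen \cite{Mc} and by Calsamiglia, Deroin
and Francaviglia \cite{CDF}. The idea of deducing a Lefschetz theorem
for a family from the vanishing of coherent cohomology is Nori's
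\cite{No}. Proposition \ref{crofton} is a special case of Kostant's
description of Schubert classes by invariant forms \cite{Ko}.
Hodge--Riemann relations for characteristic classes of positive
bundles were obtained by Ross and Toma \cite{RT}, and recently for
nef bundles by Larson--Stapledon \cite{LS} and Li--Zheng \cite{LZ}.
The Hodge bundle is nef but far from ample, and the point of Theorem
\ref{main2} is that the inequality is strict.

\vskip 30pt
\section{The Faber foliation}

We work in the analytic topology, and local statements on $\sM_g$
refer to orbifold charts. It is convenient to treat subspaces of
dimension $r=1$ and $r=2$ together. The case $r=1$ is used only in
Section 5.

\begin{definition}
Let $\pi:\sG_r=\Gr(r,\bE)\to\sM_g$ be the bundle of $r$-dimensional
subspaces $\Pi$ of $E=H^0(C,K)$, and let $Q$ be the universal
quotient bundle. We set
$$A=\ker\left(S^2\pi^*\bE\longrightarrow S^2Q\right).$$
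The fiber of $A$ is $\Pi\cdot E\subset S^2E$. Its dimension is
$n_1=g$ for $r=1$ and $n_2=2g-1$ for $r=2$.
\end{definition}

Write $\Omega^p$ for the sheaf of holomorphic $p$-forms on $\sM_g$.
The fiber of $\Omega^1$ is $H^0(C,2K)$, so multiplication of
one-forms gives a map
$$\mu:A\longrightarrow\pi^*\Omega^1.$$
Let $\Sigma\subset\sG_r$ be the locus where $\mu$ is not injective,
and put $\sG_r^\circ=\sG_r\setminus\Sigma$. For $r=1$ the locus
$\Sigma$ is empty. We drop the index when $r=2$.

Over a simply connected open set, the spaces $H^1(C,\bC)$ are
identified with a fixed vector space $H$. This gives a holomorphic
map $P:\sG_r\to\Gr(r,H)$ with $P(C,\Pi)=\Pi$.

\begin{proposition}\label{leaves}
The fibers of the local maps $P$ define a holomorphic foliation $\sF$
of $\sG_r^\circ$ with leaves of dimension $3g-3-n_r$. Its cotangent
bundle is
$$\Omega^1_\sF=\pi^*\Omega^1/\mu(A).$$
\end{proposition}
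\begin{proof}
Let $\xi\in H^1(C,T_C)$ be a tangent vector to $\sM_g$, and let
$\omega,\omega'$ be local sections of $\bE$. By the standard formula
for the derivative of the period map, the cup product of
$\nabla_\xi\omega$ and $\omega'$ is a fixed nonzero multiple of
$\xi(\omega\omega')$. Since $E$ is Lagrangian in $H$, we have
$\nabla_\xi\Pi\subset E$ if and only if $\xi$ annihilates
$\mu(\Pi\cdot E)$.

The differential $dP$ maps the vertical tangent space isomorphically
onto the subspace ${\rm Hom}(\Pi,E/\Pi)$ of ${\rm Hom}(\Pi,H/\Pi)$.
So $d\pi$ maps $\ker dP$ isomorphically onto the annihilator of
$\mu(\Pi\cdot E)$. In particular $P$ has constant rank on
$\sG_r^\circ$.
\end{proof}

By the Poincar\'e lemma with parameters, $\Omega^\bullet_\sF$ is a
resolution of $\sO_\sF$. For each $p$, Proposition \ref{leaves} gives
an exact Koszul complex on $\sG_r^\circ$,
\begin{equation}\label{koszul}
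0\to S^pA\to\cdots\to S^jA\otimes\pi^*\Omega^{p-j}\to\cdots
\to\pi^*\Omega^p\to\Omega^p_\sF\to0.
\end{equation}

Next we relate $\sF$ to the Hodge classes. Let $c_k$ be the Chern
forms of $\bE$ for the Hodge metric. For $\Pi\in\Gr(r,E)$, let
$\sigma_\Pi$ be a unit vector in the line
$\Lambda^{n_r}(\Pi\cdot E)\subset\Lambda^{n_r}S^2E$. We use the same
symbol for its image in $\Lambda^{n_r}H^0(C,2K)$. For
$(C,\Pi)\in\sG_r^\circ$, this image spans the determinant of the
conormal space of the projected leaf.

\begin{proposition}\label{crofton}
There are positive constants $b_1,b_2$, depending only on $g$, such
that at every point of $\sM_g$,
$$
c_g=b_1\int_{\Gr(1,E)}i^{n_1^2}\sigma_\Pi\wedge\bar\sigma_\Pi\,d\Pi,
\qquad
c_g\wedge c_{g-1}
=b_2\int_{\Gr(2,E)}i^{n_2^2}\sigma_\Pi\wedge\bar\sigma_\Pi\,d\Pi.
$$
Here $d\Pi$ is the $U(E)$-invariant probability measure.
\end{proposition}
\begin{proof}
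It is enough to prove the identities on the Siegel upper half space,
whose cotangent space is $S^2E$. Its algebra of invariant forms is
the cohomology of the Lagrangian Grassmannian (see \cite{vdG}),
$$
I_g=\bC[c_1,\dots,c_g]\big/
\big((1+c_1+c_2+\cdots)(1-c_1+c_2-\cdots)-1\big).
$$
The square-free monomials form a basis of $I_g$, and $I_g$ satisfies
Poincar\'e duality with top degree $g(g+1)/2$.

Let $J$ be the ideal generated by the $c_k$ with $k>g-r$. Then
$I_g/J=I_{g-r}$ has top degree $g(g+1)/2-n_r$. By duality, the
annihilator of $J$ is one-dimensional in degree $n_r$. The relations
$c_g^2=0$ and $c_{g-1}^2=2c_gc_{g-2}$ show that it is spanned by
$c_g$ for $r=1$, and by $c_gc_{g-1}$ for $r=2$.

In an orthonormal basis $\omega_1,\dots,\omega_g$ of $E$, the
curvature matrix is a positive multiple of $\theta\wedge\bar\theta$,
where $\theta$ is the symmetric matrix of covectors
$\omega_a\omega_b\in S^2E$. Choose the basis so that its first $r$
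vectors span $\Pi$. The entries in the first $r$ rows and columns of
$\theta$ are then killed by $\sigma_\Pi$. Hence
$$c_k\wedge\sigma_\Pi\wedge\bar\sigma_\Pi=0\qquad\text{for }k>g-r.$$
So each of the two integrals is a nonzero invariant form of degree
$n_r$ that annihilates $J$. This proves the identities with some
nonzero constants.

For a curvature matrix of this shape, $c_k$ is a sum of forms
$i^{k^2}\tau\wedge\bar\tau$ with $\tau$ of type $(k,0)$, by Bott and
Chern \cite{BC}. The same then holds for $c_g\wedge c_{g-1}$.
Therefore the constants are positive.
\end{proof}

Finally we recall how these forms behave at the boundary. Let $Y$ be
smooth and projective, and let $f:Y\to\Mbar_g$ be a morphism for
which the preimage of the boundary is a divisor with normal
crossings. Then every polynomial in the forms $f^*c_k$ is locally
integrable on $Y$. It defines a closed current that represents the
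same polynomial in the classes $f^*\lambda_k$. This is due to Mumford
\cite{Mu}; see also \cite[\S5]{CKS} and \cite[\S5]{Kol}.

\vskip 30pt
\section{The Lefschetz theorems}

In this section $r=2$. We reduce Theorems \ref{main1} and \ref{main2}
to the following two statements.

\begin{proposition}\label{two} We have
\begin{enumerate}
\item[i)] The locus $\Sigma$ has codimension at least $g-1$ in $\sG$;
\item[ii)] For $1\leq j\leq g-2$ and all $i$,
$$H^i(\Gr(2,E),S^jA)=0.$$
\end{enumerate}
\end{proposition}

They will be proved in the next section. Let $U\subset\sM_g$ be the
set of curves $C$ for which the fiber $\Sigma_C$ has codimension at
least $g-1$ in $\Gr(2,E)$. It is Zariski open by semicontinuity of
fiber dimension, and it is nonempty by (i).

\begin{corollary}\label{open}
Let $D$ be either a polydisc in a chart of $\sM_g$ or a point of $U$,
and let $\sG_D^\circ$ be its preimage in $\sG^\circ$. For
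$i\leq g-3$ and $1\leq j\leq g-2$,
$$
H^i(\sG_D^\circ,\sO)=H^i(D,\sO),\qquad H^i(\sG_D^\circ,S^jA)=0.
$$
\end{corollary}
\begin{proof}
On $\sG_D\cong D\times\Gr(2,E)$ both statements hold for all $i$, by
Proposition \ref{two}(ii). By Scheja's theorem \cite{Sch}, removing
an analytic subset of codimension at least $c$ from a complex
manifold does not change the cohomology of a vector bundle in degrees
at most $c-2$. Here we may take $c=g-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Let $\pi^\circ:\sG^\circ\to\sM_g$ be the projection. We claim that
for every $p$, the cone of
\begin{equation}\label{cone}
\Omega^p\longrightarrow R\pi^\circ_*\Omega^p_\sF
\end{equation}
has no cohomology sheaves in degrees less than $g-2-p$.

If $p\geq g-1$, then $\Omega^p_\sF=0$. The cone is concentrated in
degree $-1$, and $-1\geq g-2-p$.

If $p\leq g-2$, we use the resolution \eqref{koszul}, in which the
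term $S^jA\otimes\pi^*\Omega^{p-j}$ has degree $-j$. By Corollary
\ref{open}, the cone of
$\Omega^p\to R\pi^\circ_*\pi^*\Omega^p$ lies in degrees at least
$g-2$. For $1\leq j\leq p$, the $j$-th term contributes only in
degrees at least $g-2-j$. This proves the claim.

Now filter both de Rham complexes by the degree of forms. The $p$-th
graded piece is \eqref{cone}, shifted up by $p$. It follows that the
cone of
$$
\bC\simeq\Omega^\bullet\longrightarrow
R\pi^\circ_*\Omega^\bullet_\sF\simeq R\pi^\circ_*\sO_\sF
$$
has no cohomology sheaves in degrees less than $g-2$. This is a local
statement, so it remains true on $M$ and after tensoring with $\bL$.
The theorem follows from the long exact sequence of hypercohomology.
\end{proof}

On a single fiber, the same vanishing gives a statement about
canonical curves.

\begin{corollary}\label{span}
For $C\in U$, the vectors $\sigma_\Pi$ with $\Pi\in\Gr(2,E)$ span
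$\Lambda^{2g-1}H^0(C,2K)$.
\end{corollary}
\begin{proof}
Since $H^0(C,2K)$ has dimension $(g-2)+(2g-1)$, it suffices to show
that an element $\beta\in\Lambda^{g-2}H^0(C,2K)$ with
$\beta\wedge\sigma_\Pi=0$ for all $\Pi$ is zero.

Such a $\beta$ is a section, over the fiber $\sG^\circ_C$, of the
kernel of $\pi^*\Omega^{g-2}\to\Omega^{g-2}_\sF$. By \eqref{koszul},
this kernel has a resolution whose term of degree $1-j$ is a direct
sum of copies of $S^jA$, for $1\leq j\leq g-2$. Corollary \ref{open}
gives $H^{j-1}(\sG^\circ_C,S^jA)=0$ for these $j$. So the kernel has
no nonzero sections.
\end{proof}

\begin{theorem}\label{kernel}
Let $Y$ be a smooth connected projective variety of dimension $n$
with an ample class $L$. Let $f:Y\to\Mbar_g$ be a morphism whose
image meets $U$ and has codimension $e$. For a holomorphic $k$-form
$\alpha$ on $Y$, the following are equivalent:
\begin{enumerate}
\item[i)] $\lambda_g\lambda_{g-1}\,\alpha=0$ in $H^*(Y,\bC)$;
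\item[ii)] at a general point of $Y$, the form $\alpha$ lies in the
ideal generated by the pull-backs of forms of degree greater than
$g-2-e$.
\end{enumerate}
If these conditions fail, then $m=n-k-(2g-1)$ is nonnegative and
\begin{equation}\label{positive}
i^{k^2}\int_Y\lambda_g\lambda_{g-1}\,L^m\,\alpha\,\bar\alpha>0.
\end{equation}
\end{theorem}
\begin{proof}
We may blow up $Y$ so that the preimage of the boundary has normal
crossings. Pull-back is injective on cohomology and preserves the
integral. The class $L$ is now represented by a semipositive form
that is positive at a general point.

Let $y$ be a general point, and let $W\subset T_y^*Y$ be the image of
the cotangent space of $\sM_g$. Then $f(y)\in U$ and
$\dim W=3g-3-e$. Choose a complement $W'$ of $W$ and write
$$\alpha(y)=\sum_I\beta_I\wedge w_I',$$
where the $w_I'$ form a monomial basis of $\Lambda W'$ and the
$\beta_I\in\Lambda W$ are homogeneous. A nonzero $\beta_I$
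annihilates $\Lambda^{2g-1}W$ exactly when its degree exceeds
$g-2-e$. So (ii) says that $\alpha(y)\wedge\Lambda^{2g-1}W=0$. By
Corollary \ref{span}, this is equivalent to
\begin{equation}\label{wedge}
\alpha(y)\wedge f^*\sigma_\Pi=0\qquad\text{for all }\Pi.
\end{equation}

If \eqref{wedge} holds at a general point, then the form
$f^*(c_g\wedge c_{g-1})\wedge\alpha$ vanishes by Proposition
\ref{crofton}. It represents $\lambda_g\lambda_{g-1}\alpha$, so (i)
holds.

If \eqref{wedge} fails, then $k+2g-1\leq n$. By Proposition
\ref{crofton}, the integrand of \eqref{positive} is
$$
b_2\int_{\Gr(2,E)}i^{(k+2g-1)^2}\,(\alpha\wedge f^*\sigma_\Pi)
\wedge\overline{(\alpha\wedge f^*\sigma_\Pi)}\wedge L^m\,d\Pi.
$$
It is nonnegative wherever it is defined, and it is positive near
$y$. This proves \eqref{positive}, and in particular (i) fails.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
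We apply Theorem \ref{kernel} with $e=0$ and $n=3g-3$. For
$k\leq g-2$, condition (ii) forces $\alpha=0$, which gives the
inequality.

The radical $N$ of the pairing on $T^k(Y)$ is a rational Hodge
substructure, and $N^{k,0}=0$ by the inequality. Polarizable Hodge
structures are semisimple, so $N$ has a complement $N'$ in $T^k(Y)$.
The complexification of $N'$ contains $H^{k,0}(Y)$. By minimality
$N'=T^k(Y)$, so $N=0$.

For $k>g-2$, condition (ii) holds for every $\alpha$. So the
annihilator of the Faber class is a Hodge substructure containing
$H^{k,0}(Y)$, and hence contains $T^k(Y)$.
\end{proof}

\begin{remark}
Ramified covers have many holomorphic forms. Choose $3g-3$
algebraically independent rational functions on $\sM_g$, and use each
of them to pull back a double cover of $\bP^1$ of positive genus. On
any smooth projective $Y$ that is generically finite over a component
of the result, the holomorphic $k$-forms span $\Lambda^kT_y^*Y$ at a
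general point.
\end{remark}

\vskip 30pt
\section{Proof of main theorems}

It remains to prove Proposition \ref{two}. Part (ii) is the case
$r=2$ of the first lemma.

\begin{lemma}\label{acyclic}
Let $r\in\{1,2\}$ and $1\leq j\leq g-r$. Then all cohomology groups
of $S^jA$ on $\Gr(r,E)$ vanish.
\end{lemma}
\begin{proof}
Put $W=S^2E$. The sequence $0\to A\to W\otimes\sO\to S^2Q\to0$ gives
the exact complex
\begin{equation}\label{right}
0\to S^jA\to S^jW\otimes\sO\to S^{j-1}W\otimes S^2Q\to\cdots
\to\Lambda^jS^2Q\to0.
\end{equation}

The functor $\Lambda^iS^2$ is the sum of the Schur functors
$\mathbb S_\nu$ over the partitions $\nu$ of $2i$ with Frobenius
symbol $(a_1+1,\dots,a_s+1\mid a_1,\dots,a_s)$; see
\cite[\S2.3]{We}. Such a partition has $a_1+1\leq i$ rows. If $\nu$
has at most $g-r$ rows, the Borel--Weil--Bott theorem says that
$\mathbb S_\nu Q$ has no higher cohomology and that its space of
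sections is $\mathbb S_\nu E$.

Hence for $i\leq j\leq g-r$, the bundle $\Lambda^iS^2Q$ has no higher
cohomology and its space of sections is $\Lambda^iW$. By
\eqref{right}, the cohomology of $S^jA$ is that of
$$S^jW\to S^{j-1}W\otimes W\to\cdots\to\Lambda^jW.$$
This is the part of degree $j$ of the polynomial de Rham complex,
which is exact for $j\geq1$.
\end{proof}

For part (i) we study quadrics. We regard an element of $S^2E$ as a
quadratic form on $E^\vee$, and $\bP$ denotes the space of lines. Let
$\sQ_s\subset\bP(S^2\bE)$ be the closed locus of pairs $(C,[q])$ such
that $q$ has rank at most $s$ and maps to zero in $H^0(C,2K)$. A
product of two nonzero one-forms is nonzero, so $\sQ_2$ is empty.

The next lemma uses the deformation argument of Arbarello and
Cornalba \cite{AC}. Teixidor i Bigas \cite{Te} obtained a bound of
this kind for theta characteristics.

\begin{lemma}\label{rank3}
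We have $\dim\sQ_3\leq3g-4$.
\end{lemma}
\begin{proof}
For $(C,[q])\in\sQ_3$, write $q=\omega_0\omega_2-\omega_1^2$ with
linearly independent one-forms $\omega_i$. The function
$h=\omega_1/\omega_0$ is not constant, and $\omega_i=h^i\omega_0$.
Let $N=h^*\sO_{\bP^1}(1)$ and write $h=s_1/s_0$, where the sections
$s_0,s_1$ of $N$ have no common zero. Then
$$
\omega_0=\tau s_0^2,\qquad\omega_1=\tau s_0s_1,\qquad
\omega_2=\tau s_1^2
$$
for a holomorphic section $\tau$ of
$K\otimes N^{-2}=K\otimes h^*T_{\bP^1}^\vee$. Put
$$\varphi=\omega_0\,dh=\tau\,(s_0\,ds_1-s_1\,ds_0).$$
This is a nonzero holomorphic quadratic differential.

First we show that $(C,[\varphi])$ determines $[q]$ up to finitely
many choices. The divisor of $\tau$ is part of the divisor of
$\varphi$, so it has finitely many possibilities. It determines $N^2$,
and so it determines $N$ up to finitely many choices. For fixed $N$,
the Wronskian defines a morphism
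$$\Gr(2,H^0(N))\longrightarrow\bP H^0(K\otimes N^2).$$
It is linear in the Pl\"ucker coordinates and has no base points, so
it is finite. Thus there are finitely many choices of the pencil
$\langle s_0,s_1\rangle$. The pencil and $[\tau]$ determine $[q]$.

Now let $B$ be a component of $\sQ_3$, with image $Z\subset\sM_g$.
Near a general point of $B$, the map $B\to Z$ is a submersion of
manifolds. There we may choose the $\omega_i$ holomorphically, and
$h$ is a morphism from the total space of the family of curves to
$\bP^1$. So $h$ deforms along every tangent vector
$\xi\in H^1(C,T_C)$ of $Z$. This means that $dh(\xi)=0$ in
$H^1(C,h^*T_{\bP^1})$. Pairing with $\tau$ by Serre duality gives
$\xi(\varphi)=0$.

Therefore $(C,[q])\mapsto(C,[\varphi])$ maps an open subset of $B$,
with finite fibers, to the projectivized conormal bundle of the
smooth part of $Z$. That bundle has dimension at most $3g-4$.
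\end{proof}

The following bound is due to Ilic and Landsberg \cite{IL}. We
include the short argument, since we need it for singular varieties.

\begin{lemma}\label{constant}
Let $F\subset\bP(S^2E)$ be a nonempty closed irreducible subvariety
all of whose points have rank exactly four. Then $\dim F\leq g-4$.
\end{lemma}
\begin{proof}
Let $n=\dim F$ and
$$V=\{([q],[x])\in F\times\bP(E^\vee):q(x)\neq0\}.$$
This is the complement of an ample divisor, so it is affine of
dimension $n+g-1$. Its cohomology with coefficients in $\bZ/2$
therefore vanishes above that degree.

The quadrics of rank four form a single $GL(E)$-orbit, so $V\to F$ is
a fiber bundle. Its fiber is a vector bundle over the complement of a
smooth quadric in $\bP^3$, and has the homotopy type of
$\mathbb{RP}^3$. The Leray spectral sequence gives
$$H^{2n+3}(V,\bZ/2)=H^{2n}(F,\bZ/2)\neq0.$$
Hence $2n+3\leq n+g-1$.
\end{proof}

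\begin{theorem}\label{quadrics}
Every irreducible component of $\sQ_4$ has dimension $4g-7$.
\end{theorem}
\begin{proof}
The quadrics of rank at most four form an irreducible subvariety of
$\bP(S^2E)$ of dimension $4g-7$. In the corresponding bundle over
$\sM_g$, the locus $\sQ_4$ is cut out by $3g-3$ equations. So each
component has dimension at least $4g-7$.

For a curve $C$, let $m(C)$ be the dimension of the fiber
$\sQ_3(C)$, with $m(C)=-1$ if that fiber is empty. The intersection
of $\sQ_4(C)$ with $m(C)+1$ general hyperplanes consists of quadrics
of rank exactly four. By Lemma \ref{constant}, it is empty or has
dimension at most $g-4$. Therefore
$$\dim\sQ_4(C)\leq m(C)+g-3.$$

Let $B$ be a component of $\sQ_4$, with image $Z\subset\sM_g$, and
let $m$ be the value of $m(C)$ at a general point of $Z$. We have
$$\dim Z+m\leq3g-4.$$
This follows from Lemma \ref{rank3} if $m\geq0$, and it is trivial if
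$m=-1$. So $\dim B\leq\dim Z+m+g-3\leq4g-7$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{two}(i)]
A pair $(C,\Pi)$ lies in $\Sigma$ exactly when $\Pi\cdot E$ contains
a nonzero element $q$ that maps to zero in $H^0(C,2K)$. Such a $q$
has rank three or four, so $(C,[q])\in\sQ_4$.

The condition $q\in\Pi\cdot E$ says that the subspace
$\Pi^\perp\subset E^\vee$, of codimension two, is isotropic for $q$.
For a form of rank three or four these are the maximal isotropic
subspaces, and they form a curve. Hence
$$\dim\Sigma\leq\dim\sQ_4+1=4g-6.$$
Since $\dim\sG=(3g-3)+2(g-2)=5g-7$, the codimension of $\Sigma$ is at
least $g-1$.
\end{proof}

This completes the proofs of Theorems \ref{main1} and \ref{main2}.

\vskip 30pt
\section{Curves of compact type}

On the moduli space of curves of compact type, the role of the Faber
class is played by $\lambda_g$. By Proposition \ref{crofton}, the
corresponding foliation is the isoperiodic foliation $\sF$ of
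$\sG_1=\bP(\bE)$, whose leaves have dimension $2g-3$. It has no
singular locus, so no generality assumption on the curves is needed.

\begin{theorem} We have
\begin{enumerate}
\item[i)] For $M$ and $\bL$ as in Theorem \ref{main1}, the map
$$H^k(M,\bL)\longrightarrow H^k(\sG_{1,M},\sO_\sF\otimes\bL)$$
is bijective for $k<g-1$ and injective for $k=g-1$;
\item[ii)] Let $Y$ be smooth, connected and projective, and let
$f:Y\to\Mbar_g$ be a morphism whose image meets $\sM_g$ and has
codimension $e$. Then multiplication by $\lambda_g$ is injective on
$T^k(Y)$ for $k\leq g-1-e$.
\end{enumerate}
\end{theorem}
\begin{proof}
On a fiber $\bP(E)$ we have $S^jA=S^jE\otimes\sO(-j)$. This bundle
has no cohomology for $1\leq j\leq g-1$, and has cohomology only in
degree $g-1$ for $j\geq g$. By \eqref{koszul}, the cone of
$\Omega^p\to R\pi_*\Omega_\sF^p$ is zero for $p\leq g-1$, and lies in
degrees at least $g-1-p$ for all $p$. Part (i) now follows as in the
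proof of Theorem \ref{main1}. On a single fiber, the same computation
shows that a nonzero element of $\Lambda^pH^0(C,2K)$ with
$p\leq g-1$ cannot annihilate every $\sigma_\Pi$.

For (ii), let $\alpha$ be a nonzero holomorphic $k$-form, and use the
notation of the proof of Theorem \ref{kernel}. Choose $I$ with
$\beta_I\neq0$, and lift $\beta_I$ to
$\tilde\beta\in\Lambda H^0(C,2K)$. Let $\nu$ span the determinant of
the $e$-dimensional kernel of $H^0(C,2K)\to W$. Then
$\nu\wedge\tilde\beta$ is nonzero of degree at most $g-1$. So
$\nu\wedge\tilde\beta\wedge\sigma_\Pi\neq0$ for some $\Pi$, and hence
$\alpha(y)\wedge f^*\sigma_\Pi\neq0$.

As before, Proposition \ref{crofton} gives $\lambda_g\alpha\neq0$.
The kernel of $\lambda_g$ on $T^k(Y)$ is thus a Hodge substructure
with no part of type $(k,0)$, so it is zero.
\end{proof}

Theorems \ref{main1} and \ref{main2} suggest the following statement,
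which we have not been able to prove. Recall that the lowest weight
part $W_kH^k(M,\bQ)$ of a smooth variety $M$ consists of the classes
that extend to a smooth compactification.

\begin{conjecture}\label{conj}
Let $M\to\sM_g$ be a finite \'etale cover and let $k\leq g-2$. The
pairing
$$
(\alpha,\beta)\longmapsto
\int\lambda_g\lambda_{g-1}\,\lambda_1^{g-2-k}\,\alpha\,\beta
$$
is perfect on $W_kH^k(M,\bQ)$.
\end{conjecture}

The integral is taken over any smooth compactification of $M$ that
maps to $\Mbar_g$. By Theorem \ref{main1}, a nonzero class in this
range stays nonzero along the Faber foliation, whatever its Hodge
type. What is missing is a Hodge--Riemann inequality along the
leaves. For holomorphic forms that inequality holds pointwise, which
is how Theorem \ref{main2} was proved. For classes of type $(d,d)$ it
would require a global argument on leaves that are in general not
compact.

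\end{document}
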